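\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\thn}[1]{\|#1\|_{\mathrm{th}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\title{The discrepancy of $k$ permutations is $\Theta(\sqrt{\log k}\,\log n)$ for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

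\begin{document}
\maketitle

\begin{abstract}
Given $k$ permutations of $n$ vertices, one wants a red--blue coloring that is nearly balanced on every interval of every permutation. Spencer, Srinivasan and Tetali showed that imbalance $O(\sqrt k\log n)$ is always achievable, and Newman and Nikolov showed that $\Omega(\log n)$ is sometimes necessary when $k=3$. We determine the dependence on $k$: for $3\le k\le(\log n)^{1/30}$, the worst--case discrepancy is $\Theta(\sqrt{\log k}\,\log n)$, with absolute implied constants. The upper bound improves the coefficient of $\log n$ exponentially. The lower bound holds for all $3\le k\le n$ and confirms a conjecture of Franks.
\end{abstract}

\section{Introduction}

The discrepancy of a collection $\mathcal A$ of subsets of $[n]$ is
$$\min_{\chi:[n]\to\{\pm1\}}\ \max_{S\in\mathcal A}|\chi(S)|,\qquad\text{where }\chi(S)=\sum_{i\in S}\chi(i).$$
A \emph{$k$--permutation family} consists of the initial segments of $k$ linear orders on $[n]$. Using all intervals instead changes the discrepancy by a factor of at most two. Let $D_k(n)$ be the largest discrepancy of such a family.

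One has $D_1(n)=D_2(n)=1$ \cite{Sp87}, and Beck asked whether $D_3(n)$ is bounded. It is not.

\begin{thm}[\cite{NN11,NNN12}]\label{thm:nn}
$D_3(n)=\Omega(\log n)$.
\end{thm}

In the other direction, Bohus \cite{Bo90} proved $D_k(n)=O(k\log n)$, and partial coloring improves this as follows.

\begin{thm}[\cite{SST01}]\label{thm:sst}
$D_k(n)=O(\sqrt k\log n)$.
\end{thm}

For fixed $k\ge 3$ the discrepancy is therefore of order $\log n$, with a coefficient between a constant and $\sqrt k$. To our knowledge these are the best published bounds on that coefficient; see \cite[Section 2.3]{BN26} for a recent account of the problem. Franks simplified the proof of Theorem~\ref{thm:nn} and proposed that the coefficient is unbounded.

\begin{conj}[\cite{Fr18}]\label{conj}
$D_k(n)=\Omega(f(k)\log n)$ for some function $f(k)\to\infty$.
\end{conj}

We find the order of the coefficient. Our main result is that Theorem~\ref{thm:sst} is very far from tight.

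\begin{thm}\label{thm:upper}
If $3\le k\le(\log n)^{1/30}$, then $D_k(n)=O(\sqrt{\log k}\,\log n)$.
\end{thm}

We also prove the matching lower bound, which is Conjecture~\ref{conj} with the best possible $f$.

\begin{thm}\label{thm:lower}
If $3\le k\le n$, then $D_k(n)=\Omega(\sqrt{\log k}\,\log n)$.
\end{thm}

All implied constants in this paper are absolute, and logarithms are natural. Theorem~\ref{thm:upper} needs some restriction on $k$, because Hadamard matrices give $D_k(n)=\Omega(\sqrt k)$ for $k\le n$. We have not optimized the exponent $1/30$, and we do not determine $D_k(n)$ for larger $k$. The proof does not give an efficient algorithm.

The idea of the upper bound is as follows. Partial coloring works from fine scales to coarse ones and loses $\sqrt k$ at each scale. The loss can be shared unevenly among the permutations, but at a fine scale one does not yet know which intervals the coarser scales will damage. We reverse the order. We build a hierarchy in which each level can be recolored without changing its effect on coarser scales, and we color it from the top down, protecting the intervals that are already in danger. The proof draws on the recent solution of the Koml\'os conjecture \cite{GFL26,KL26}, on covering properties of stable lattices, and on the minimal fragment method of Park and Pham \cite{PP24}.

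Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:upper} deduces Theorem~\ref{thm:upper} from three propositions, which are proved in Sections~\ref{sec:round}--\ref{sec:absorb}. Section~\ref{sec:lattice} supplies the lattice estimate that we need.

\section{Set systems of Newman--Nikolov type}\label{sec:lower}

As in \cite{NN11,Fr18}, the vertices are strings and the permutations are lexicographic orders. We follow Franks in choosing an unbalanced interval one letter at a time. The new part is a family of orders on an alphabet of size $2^{O(d)}$ for which each letter gains $\Omega(d^{3/2})$.

\begin{defin}
A \emph{threshold matrix} has entries $\one[a(x)<b(y)]$, where $a$ and $b$ are real functions of the column $x$ and the row $y$. Let $\thn M$ be the least value of $\sum_j|\lambda_j|$ over all expressions $M=\sum_j\lambda_jG_j$ with $\lambda_j\in\mathbb C$ and $G_j$ threshold matrices.
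\end{defin}

Real coefficients suffice for real $M$. The norm does not increase when rows or columns are repeated, deleted, or replaced by zeros. Hence it grows by a factor of at most $9$ when the entries are multiplied by $u(y)v(x)$, if $u$ and $v$ have modulus one and take at most three values each.

\begin{prop}\label{prop:matrix}
For every power $d$ of $3$ there are a real matrix $M$ with $2^{O(d)}$ rows and columns and a $0/1$ vector $\pi$ such that $\thn M\le1$, and $\|Mv\|_\infty=\Omega(d^{3/2})$ for every integer vector $v\equiv\pi\pmod2$.
\end{prop}

We first deduce the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Form an alphabet with two \emph{probes} $(y,+)$ and $(y,-)$ for each row $y$. Give each column $x$ one letter if $\pi_x=1$ and two letters if $\pi_x=0$. Add a dummy letter if necessary to make the size $r=2^{O(d)}$ of the alphabet odd.

Given a threshold matrix $G$ and a sign $s$, define an order $<$ as follows. The probes of sign $-s$ come first. Next come the probes of sign $s$ and the column letters, sorted by their values of $b$ and $a$, with probes first in a tie. The dummy is last. Obtain $<'$ by moving the column letters behind all the probes. For a letter $e$ and a probe $p$, the difference $\one[e<p]-\one[e<'p]$ equals $G_{y,x}$ if $p=(y,s)$ and $e$ belongs to column $x$, and is zero otherwise.

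By Carath\'eodory's theorem we therefore get $m=2^{O(d)}$ orders $<_j$ and coefficients with $\sum_j|\lambda_j|\le4$ such that
$$\sum_j\lambda_j\one[e<_j(y,\pm)]=\begin{cases}\pm M_{y,x}&\text{if $e$ belongs to column $x$,}\\0&\text{if $e$ is a probe or the dummy.}\end{cases}$$
Extend these orders lexicographically to strings of length $D$, and let $\chi$ color the strings. For a string $u$ of length at most $D$, let $\chi(u)$ be the sum of the colors of its extensions. This number is odd. If $E_{j,a}$ is the set of strings preceding $a=a_1\dots a_D$ in the $j$th order, then
$$\sum_j\lambda_j\chi(E_{j,a})=\sum_{i=1}^D\ \sum_e\chi(a_1\dots a_{i-1}e)\sum_j\lambda_j\one[e<_ja_i].$$
When $a_i=(y,\pm)$, the $i$th term is $\pm(Mv)_y$, where $v\equiv\pi\pmod 2$ depends only on $a_1,\dots,a_{i-1}$. Choosing the letters in turn makes every term $\Omega(d^{3/2})$. Thus the discrepancy is $\Omega(d^{3/2}D)$.

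If $k$ exceeds a large constant, take $d=\Theta(\log k)$ with $m,r\le k$, and take $D=\lfloor\log n/\log r\rfloor=\Omega(\log n/d)$. Place the unused vertices at the end of every order. For bounded $k$, use Theorem~\ref{thm:nn}.
\end{proof}

The singular values of a threshold matrix are spread over many scales. We bring them to a common scale by averaging, using randomized encodings in the sense of \cite{IK00,AIK11}. Put $\sgn(0)=0$, $\sgn(1)=1$ and $\sgn(2)=-1$ on $\F_3$. Draw $c\in\F_3^d$ by choosing $j\in[d]$ uniformly, taking $c_1,\dots,c_{j-1}$ uniform and $c_j$ uniform and nonzero, and setting the later coordinates to zero. Write $\lead(c)=\sgn(c_j)$.

\begin{lem}\label{lem:encode}
For some $m=O(d)$ there are a random affine map $E:\F_3^d\to\F_3^m$, independent of $c$, and a function $\Dec:\F_3^m\to\F_3$ such that $\Pr[E(z)=\eta]\le3^{1-m}$ for all $z$ and $\eta$, and
$$\E\big[\lead(c)\sgn(\Dec(E(c)))\big]\ge\tfrac12.$$
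\end{lem}

\begin{proof}
Say that a class of functions $\F_3^d\to\F_3$ has \emph{length $m$} if there is a map $\Dec:\F_3^m\to\F_3$, with fibers of equal size, having the following property. For each $F$ in the class there is a random affine map $E$ such that, for every $z$, the vector $E(z)$ is uniform on $\Dec^{-1}(F(z))$.

The class of functions of one coordinate has length $3$. Indeed, for $F=\alpha z_j^2+\beta z_j+\gamma$, take $r_1,r_2$ uniform, $\Dec(\eta)=\eta_1\eta_2+\eta_3$, and
$$E(z)=\big(\alpha z_j+r_1,\ z_j+r_2,\ F(z)-(\alpha z_j+r_1)(z_j+r_2)\big).$$

Suppose that $\mathcal F$ has length $m$ and is closed under adding constants, and that $\mathcal G$ has length $m'$ and is closed under composition with maps $\F_3\to\F_3$. We claim that the class of \emph{selections} $z\mapsto F_{G(z)}(z)$, with $F_0,F_1,F_2\in\mathcal F$ and $G\in\mathcal G$, has length $3m+2m'$. Choose $r,s_0,s_1,s_2\in\F_3$ uniformly, and independently encode the five functions
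$$F_{w-r}+s_w\quad(w\in\F_3),\qquad G+r,\qquad s_{G+r}.$$
If these decode to $f_0,f_1,f_2,u,s$, output $f_u-s$. For fixed $z$, the tuple $(f_0,f_1,f_2,u)$ is uniform and $s$ is determined by it and the output. So the encoding is uniform on the required fiber. Selections are again closed under adding constants. Induction now shows that the functions of at most $a$ coordinates have length $2\cdot3^a-3$.

We look for the last nonzero coordinate of $c$ by ternary search, in the spirit of Nisan's protocol for comparing integers \cite{Ni93}. Given an interval of $3^h$ coordinates with $h\ge1$, inspect the first $a_h=\lceil h/4\rceil+2$ coordinates of each of its last two thirds (all of them if there are fewer). Continue in the last third in which a nonzero entry is seen, or in the first third if none is seen. When one coordinate remains, output it.

The search leaves the interval containing $j$ at height $h$ only if $a_h$ specified uniform coordinates vanish. It therefore outputs $c_j$ except with probability $\sum_{h\ge1}3^{-a_h}=2/9$. It is built from selections whose lengths satisfy $m_h=3m_{h-1}+O(3^{h/2})$, so $m_h=O(3^h)$.
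\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:matrix}]
For $z\in\F_3^d$ let $H(z)$ be $\sgn$ of its first nonzero coordinate, with $H(0)=0$. Summing $\one[x<y]-\one[y<x]$ over the lexicographic orders given by the three cyclic shifts of $0<1<2$ yields $H(y-x)$. This matrix therefore has norm at most $6$. With $\zeta=e^{2\pi\mathrm i/3}$, conditioning on $j$ gives
$$\E_c\big[\lead(c)\zeta^{c\cdot z}\big]=\frac{\mathrm i\sqrt3}{2d}H(z).$$
For $x,y\in\F_3^m$ define
$$M_1(y,x)=d\;\E_{E,c}\big[\lead(c)\,\zeta^{E(c)\cdot(y-x)}\big].$$
A fixed map $E(c)=Ac+a$ contributes $\frac{\mathrm i\sqrt3}2\zeta^{a\cdot y}\zeta^{-a\cdot x}H(A^Ty-A^Tx)$, so $\thn{M_1}=O(1)$.

Let $N=3^m$ and $\phi(\eta)=\E[\lead(c)\one[E(c)=\eta]]$. The singular values of $M_1$ are $dN|\phi(\eta)|$. Lemma~\ref{lem:encode} gives $|\phi|\le3/N$ and $\sum_\eta|\phi(\eta)|\ge1/2$. Hence at least $r=\lceil N/12\rceil$ singular values are at least $d/4$. By the Cauchy--Binet formula, one of the at most $4^N$ minors of order $r$ has modulus at least $2^{-N}(d/4)^r$. Replace this submatrix $X+\mathrm iY$ by $\left(\begin{smallmatrix}X&-Y\\Y&X\end{smallmatrix}\right)$. We obtain a real square matrix $M_2$ of order $r'=2r$ with
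$$\thn{M_2}=O(1),\qquad|\det M_2|^{1/r'}=\Omega(d).$$

Next we tensor with the matrix of all sign vectors, much as in \cite{LN24}. For $s\in\{\pm1\}^d$ and $a\in[d]$, and with $g$ uniform in $\{\pm1\}^d$, set
$$M\big((y,s),(x,a)\big)=M_2(y,x)\,\E_g\big[\operatorname{sign}\langle g,s\rangle\,g_a\big]=\gamma M_2(y,x)s_a.$$
Here $\gamma=\E|\sum_ag_a|/d=\Theta(d^{-1/2})$, and $\thn M=O(1)$. For $v=(v_1,\dots,v_d)$ we have $\|Mv\|_\infty=\gamma\max_y\sum_a|(M_2v_a)_y|$. The unit ball of this norm has volume
$$\big((2/\gamma)^d/d!\big)^{r'}|\det M_2|^{-d}=\big(O(d^{-3/2})\big)^{dr'}.$$
So the covering radius $\mu$ of $\Z^{dr'}$ in this norm is $\Omega(d^{3/2})$. If every parity class contained a vector of norm at most $t$, then rounding first to $\frac12\Z^{dr'}$ would give $\mu\le\mu/2+t/2$, as in \cite{LSV86}. Some parity class therefore contains no vector of norm less than $\mu$. Rescaling $M$ by a constant completes the proof.
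\end{proof}

\section{Coloring from the top down}\label{sec:upper}

Fix $k$ orders on $[n]$, where $3\le k\le(\log n)^{1/30}$. We may assume that $n$ exceeds any given absolute constant. Set
$$L=\log n,\qquad\delta=k^{-3},\qquad J=k^3-5,\qquad\ell=\lceil n^{6\delta}\rceil,\qquad b=20k^2.$$
Note that $n^{\delta/k}$ exceeds any fixed power of $L$. Vectors indexed by subsets of $[n]$ are extended by zero. For $x\in\R^n$ and one of the orders $\sigma$, let $x(\sigma,i)$ be the sum of $x$ over the initial segment of $\sigma$ ending at $i$. Put $\|x\|=\max_{\sigma,i}|x(\sigma,i)|$.

\begin{defin}
A \emph{block system} consists of a partition of $[n]$ into intervals of $\sigma$, called \emph{blocks}, for each $\sigma$. Blocks of different orders count as different. Let $B(\sigma,i)$ be the block of $\sigma$ containing $i$, and let $x[\sigma,i]$ be the sum of $x$ over the part of that block up to and including $i$. A vector is \emph{balanced} if it sums to zero on every block. For a balanced vector, $x(\sigma,i)=x[\sigma,i]$.
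\end{defin}

The first proposition rounds a vector with small errors inside blocks. Blocks of larger weight receive smaller errors.

\begin{prop}\label{prop:round}
Suppose that every block of a block system contains at most $\ell$ elements of $T\subseteq[n]$. Let $w_B\ge1/k$ be weights with $\sum_\sigma w_{B(\sigma,i)}\le2$ for all $i\in T$. Let $U$ be a matrix whose columns are indexed by $T$ and have Euclidean norm at most $2$. Given $x\in\R^T$, reals $\theta_{\sigma,i}$, and masses $m_i\ge0$ for $i\in[n]$, there is $\eps\in\R^T$ such that $x+\eps$ has odd integer entries on $T$,
\begin{equation}\label{eq:sup}
\|\eps\|_\infty<3,\qquad\|U\eps\|_\infty=O(1),\qquad\max_{\sigma,i}|\eps[\sigma,i]|=O(k\log\ell),
\end{equation}
and
\begin{equation}\label{eq:mgf}
\sum_im_i\cosh\Big(\sum_\sigma\theta_{\sigma,i}\,\eps[\sigma,i]\Big)\le20\sum_im_i\exp\Big(O(\log k\log\ell)\sum_\sigma\frac{\theta_{\sigma,i}^2}{w_{B(\sigma,i)}}\Big).
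\end{equation}
\end{prop}

In the other two propositions, $P$ is a random set containing each vertex independently with probability $n^{-3\delta}$. The second proposition gives the hierarchy. At each level, a small \emph{core} can exactly cancel the change in block sums caused by recoloring.

\begin{prop}\label{prop:levels}
With probability $1-o(1)$ there are sets $[n]=S_1\supseteq\dots\supseteq S_{J+1}$ with $|S_{J+1}|\le\ell$, and for each $\tau\le J$ a block system and a core $C_\tau\subseteq S_{\tau+1}\cap P$, with the following properties. Here $S_\tau=\emptyset$ for $\tau>J+1$.
\begin{enumerate}[label=(\roman*)]
\item Each block of level $\tau$ contains at most $\ell$ elements of $S_\tau$ and at most $b$ elements of $C_\tau$. If it meets $S_{\tau+6}$, it is a singleton.
\item There is a linear map $U_\tau:\R^{S_\tau\setminus S_{\tau+1}}\to\R^{C_\tau}$, with columns of Euclidean norm at most $2$, such that $z-U_\tau z$ is balanced at level $\tau$ for every $z$.
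\item For every integer vector $z$ there is $g\in\Z^{C_\tau}$ such that $g-U_\tau z$ is balanced at level $\tau$ and $\|g-U_\tau z\|_\infty=O(\sqrt L)$.
\end{enumerate}
\end{prop}

These corrections leave odd integers other than $\pm1$ on $P$. The third proposition removes them.

\begin{prop}\label{prop:absorb}
With probability $1-o(1)$ there is $A\subseteq[n]\setminus P$ with the following property. For every $g\in\Z^P$ with $\|g\|_\infty\le L$, some $\chi_A\in\{\pm1\}^A$ satisfies $\|\chi_A-2g\|=O(k^{12}(1+\|g\|_\infty))$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $P$ for which the last two propositions hold. The sets $T_\tau=S_\tau\setminus(S_{\tau+1}\cup A)$, for $\tau\le J+1$, partition $[n]\setminus A$.

\emph{A provisional rounding.} Start with $x^1=0$. For $\tau=1,\dots,J$, apply Proposition~\ref{prop:round} to $x^\tau|_{T_\tau}$, using the blocks of level $\tau$, the matrix $U_\tau$, and weights $1/k$. Call the result $\bar\eps^\tau$, and put
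$$x^{\tau+1}=x^\tau|_{S_{\tau+1}}-U_\tau\bar\eps^\tau.$$
By induction, $x^\tau$ is supported on $S_\tau\cap P$ and has entries $O(J)$. At the top, apply the proposition with one block per order and weights $1/k$. This rounds $x^{J+1}$ to a vector $\chi^{J+1}=x^{J+1}+\nu^{J+1}$ that is odd on $T_{J+1}$, with $\|\nu^{J+1}\|=O(k\log\ell)$.

\emph{Replacing the provisional choices.} For each $\tau\le J$, let $\eps^\tau$ be any output of Proposition~\ref{prop:round} for the same vector, blocks and matrix, with any choice of $w,\theta,m$. Put $\chi^\tau=x^\tau|_{T_\tau}+\eps^\tau$. The vector $z=(\eps^\tau-\bar\eps^\tau)/2$ is integral, so Proposition~\ref{prop:levels}(iii) supplies a vector $g^\tau$. Define
$$\nu^\tau=\chi^\tau-2g^\tau+x^{\tau+1}-x^\tau=(\eps^\tau-U_\tau\eps^\tau)-2(g^\tau-U_\tau z).$$
This vector is supported on $S_\tau$ and is balanced at level $\tau$. It differs from $\eps^\tau$ only on $C_\tau$, by entries of size $O(\sqrt L)$. Consequently
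\begin{equation}\label{eq:nu}
\nu^\tau(\sigma,i)=\eps^\tau[\sigma,i]+O(b\sqrt L)=\eps^\tau[\sigma,i]+O(\delta L).
\end{equation}
By \eqref{eq:sup}, there is a number $\omega=O(L/k^2)$ such that $\|\nu^\tau\|\le\omega$ for all $\tau\le J+1$, whatever choices are made.

Let $Y_\tau=\sum_{\tau'>\tau}\nu^{\tau'}$. Telescoping gives $Y_0=\sum_\tau\chi^\tau-2\sum_\tau g^\tau$. Thus $Y_0$ vanishes on $A$, equals $\pm1$ outside $A\cup P$, and has odd entries of size $O(J\sqrt L)$ on $P$. Write $Y_0=\chi'+2g$, where $\chi'$ colors $[n]\setminus A$ and $g\in\Z^P$. Proposition~\ref{prop:absorb} gives a full coloring with
$$\|\chi'+\chi_A\|\le\|Y_0\|+O(k^{15}\sqrt L)=\|Y_0\|+O(L).$$
It remains to choose $\eps^J,\eps^{J-1},\dots,\eps^1$, in that order, so that $\|Y_0\|=O(\sqrt{\log k}\,L)$.

\emph{The potential.} Put $\Delta=L/\log k$ and $\lambda=1/\sqrt{\log k}$, and let
$$\Psi_\tau(i)=\Delta\log\sum_\sigma\cosh\big(Y_\tau(\sigma,i)/\Delta\big).$$
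Let $N_\tau(i)$ consist of $i$ and the elements of $T_\tau$ sharing a block of level $\tau$ with $i$. Thus $|N_\tau(i)|\le k\ell+1$. Define
$$\mu_0(i)=1,\qquad\mu_\tau(i')=\sum_{i:\,i'\in N_\tau(i)}\mu_{\tau-1}(i),\qquad\Phi_\tau=\sum_i\mu_\tau(i)e^{\lambda\Psi_\tau(i)}.$$
We have $\Phi_J\le n(k\ell+1)^Je^{\lambda(L+\omega)}=e^{O(L)}$. We will show that, given $Y_\tau$, one can choose $\eps^\tau$ with
\begin{equation}\label{eq:step}
\Phi_{\tau-1}\le e^{O(\delta L)}\Phi_\tau.
\end{equation}
Then $\Phi_0=e^{O(L)}$, and $\|Y_0\|\le\max_i\Psi_0(i)+\Delta\log2=O(L/\lambda)$, as required.

\emph{The weights.} Let
$$\gamma_{\sigma,i}=\cosh\big(Y_\tau(\sigma,i)/\Delta\big)\,e^{-\Psi_\tau(i)/\Delta},$$
so that $\sum_\sigma\gamma_{\sigma,i}=1$. For a block $B$ of $\sigma$ at level $\tau$, take $w_B=1/k+\min_{i\in B\cap T_\tau}\gamma_{\sigma,i}$, or $w_B=1$ if $B$ misses $T_\tau$. These weights satisfy the hypothesis of Proposition~\ref{prop:round}.

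Write $\Psi^*(i)=\max_{i'\in N_\tau(i)}\Psi_\tau(i')$, and call $i$ \emph{leading} if $\Psi_\tau(i)\ge\Psi^*(i)-\omega$. By Proposition~\ref{prop:levels}(i), the function $\nu^{\tau'}(\sigma,\cdot)$ is constant on each level--$\tau$ block of $\sigma$ when $\tau'\ge\tau+6$. Hence $Y_\tau(\sigma,\cdot)$ varies by at most $10\omega$ on such a block. If $i$ is leading and $i'\in B(\sigma,i)\cap T_\tau$, it follows that $\gamma_{\sigma,i}\le e^{11\omega/\Delta}\gamma_{\sigma,i'}=O(\gamma_{\sigma,i'})$. Therefore
\begin{equation}\label{eq:variance}
\sum_\sigma\gamma_{\sigma,i}^2/w_{B(\sigma,i)}=O(1)\qquad\text{for leading }i.
\end{equation}

The function $F(y)=\Delta\log\sum_\sigma\cosh(y_\sigma/\Delta)$ on $\R^k$ is $1$--Lipschitz for $\|\cdot\|_\infty$, and its second derivative in a direction $v$ is at most $\|v\|_\infty^2/\Delta$. For leading $i$, let $\theta_{\sigma,i}=\lambda\,\partial_\sigma F(Y_\tau(\cdot,i))$, so that $|\theta_{\sigma,i}|\le\lambda\gamma_{\sigma,i}$. For other $i$, let $\theta_{\sigma,i}=0$. In both cases
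$$\lambda\Psi_{\tau-1}(i)\le\lambda\Psi^*(i)+\sum_\sigma\theta_{\sigma,i}\,\eps^\tau[\sigma,i]+O(\delta L).$$
For leading $i$ this follows from Taylor's theorem, \eqref{eq:nu}, and $\omega^2/\Delta=O(\delta L)$. For other $i$ it follows from the Lipschitz bound.

Apply \eqref{eq:mgf} with $m_i=\mu_{\tau-1}(i)e^{\lambda\Psi^*(i)}$. The definition of $\mu_\tau$ gives $\sum_im_i\le\Phi_\tau$. By \eqref{eq:variance}, each exponent on the right of \eqref{eq:mgf} is $O(\lambda^2\log k\log\ell)=O(\delta L)$. This proves \eqref{eq:step}.
\end{proof}

\section{Rounding within blocks}\label{sec:round}

Karingula and Lovett \cite{KL26} simplified the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26}. We need a version of their main lemma in which the allowed coefficients depend on earlier choices. The proof is their splitting argument. Below, $\rho+v$ denotes the translate of a measure $\rho$ by $v$.

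\begin{lem}\label{lem:balance}
Let $\rho$ be a compactly supported probability measure on $\R^d$ with mean $\bar x$, and suppose $d_{\rm TV}(\rho,\rho+5v_j)\le1/5$ for $j=1,\dots,N$. For each $j$, fix a rule assigning to $(\alpha_1,\dots,\alpha_{j-1})$ a coset of $2\Z$ in $\R$. Then there are $\alpha_j\in[-5/2,5/2]$, each in its assigned coset, with $\bar x+\sum_j\alpha_jv_j\in\conv(\supp\rho)$.
\end{lem}

\begin{proof}
Induct on $N$, in all dimensions at once. The case $N=0$ is clear. Put $v=\frac52v_N$ and $\rho^\pm=\rho\pm v$, and consider the probability measure
$$\rho'=\tfrac12\max(\rho^+,\rho^-)\otimes\delta_0+\tfrac12\min(\rho^+,\rho^-)\otimes\delta_1$$
on $\R^{d+1}$. Its mean is $(\bar x,\beta)$ with $\beta\ge2/5$. Sorting pairs of numbers does not increase their $\ell_1$ distance, so $\rho'$ satisfies the hypothesis for the vectors $(v_j,0)$ with $j<N$. By induction, for suitable $\alpha_j$ the point $(\bar x+\sum_{j<N}\alpha_jv_j,\beta)$ is a convex combination of points $(y,e)\in\supp\rho'$.

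If $e=0$, at least one of $y\pm v$ lies in $\supp\rho$. If $e=1$, both do, and such points have total weight $\beta$. So $\bar x+\sum_{j<N}\alpha_jv_j+sv\in\conv(\supp\rho)$ for all $s$ in a closed subinterval of $[-1,1]$ of length $2\beta$. The corresponding values $\alpha_N=\frac52s$ fill an interval of length at least $2$, which meets every coset of $2\Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Let $R=240$ and $\kappa=(4R)^{-2}$. Let $s$ be a power of two in $[k^2/\kappa,2k^2/\kappa]$, and put $t=1+\log_2s=O(\log k)$. We remove the elements of $T$ one at a time, calling the remaining ones \emph{alive}. To each element we attach a direction, as in the Gram--Schmidt walk \cite{BDGL18}.

Each block has its own sequence of \emph{epochs}. A new epoch begins when the number of alive elements in the block falls below $1/k$ of its value at the start of the current epoch. There are at most $1+\log\ell/\log k$ nonempty epochs. At the start of an epoch, cut the alive elements of the block into consecutive \emph{full pieces} of size $s$ and one shorter remainder. Divide each piece, including the remainder, into dyadic intervals at each of the $t$ scales $1,2,\dots,s$.

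At a given time let $a$ elements be alive. Let $H$ be the space of vectors on the alive elements that sum to zero on every current full piece. There are at most $k^2a/s\le\kappa a$ such pieces, so $\dim H\ge(1-\kappa)a$. For a vector $z$ on the alive elements, let $Vz$ consist of $Uz$ together with the numbers $\sqrt{w_B/t}\sum_{i\in I}z_i$, one for each block $B$ and each current dyadic interval $I$ of $B$. Every column of $V$ has squared norm at most $4+2=6$.

Put $M=I+\kappa V^TV$, and let $G$ be the inverse of the compression of $M$ to $H$, extended by zero on $H^\perp$. Then
$$\Tr G\ge\frac{(\dim H)^2}{\Tr M}\ge\frac{(1-\kappa)^2a}{1+6\kappa}\ge\frac a{1+9\kappa}.$$
Choose $i$ with $G_{ii}\ge1/(1+9\kappa)$, and set $z^i=Ge_i/G_{ii}\in H$. Its $i$th coordinate is $1$, and $(z^i)^TMz^i=1/G_{ii}$. Hence
$$v_i=\big(\kappa^{-1/2}(z^i-e_i),\ Vz^i\big)$$
has Euclidean norm at most $3$. Remove $i$ and continue. We place all the $v_i$ in one space, with separate coordinates for the intervals of different epochs. The vector $v_i$ is zero on epochs that are not current when $i$ is removed.

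We will take $\eps=\sum_i\alpha_iz^i$. Write $\xi=\sum_i\alpha_iv_i$. The first coordinates of $\xi$ are $\kappa^{-1/2}(\eps-\alpha)$ and $U\eps$. Within one epoch, an initial segment of a block consists of full pieces, on which the directions of that epoch sum to zero, and at most $t$ dyadic intervals. Summing over epochs, $\eps[\sigma,i]$ equals $\sqrt{t/w_{B(\sigma,i)}}$ times a sum of $O(\log\ell)$ coordinates of $\xi$. Different orders use different coordinates. Thus $\sum_\sigma\theta_{\sigma,i}\eps[\sigma,i]=\langle f_i,\xi\rangle$ for fixed vectors $f_i$ with
$$\|f_i\|_2^2=O(\log k\log\ell)\sum_\sigma\theta_{\sigma,i}^2/w_{B(\sigma,i)}.$$

Let $X$ have independent coordinates with density $R^{-1}\cos^2(\pi y/2R)$ on $[-R,R]$. If $\varphi$ is the square root of the joint density, then $\|\partial_u\varphi\|_{L^2}=\pi\|u\|_2/2R$. By Cauchy--Schwarz, $d_{\rm TV}(X,X+u)\le\pi\|u\|_2/2R$, which is at most $1/10$ for $u=5v_i$. The set
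$$K=\Big\{y:\ \|y\|_\infty\le R,\quad\sum_im_i\cosh\langle f_i,y\rangle\le20\sum_im_ie^{R^2\|f_i\|_2^2/2}\Big\}$$
is compact, convex and symmetric. Hoeffding's lemma and Markov's inequality give $\Pr[X\in K]\ge19/20$. The law of $X$ conditioned on $K$ therefore has mean zero and satisfies the hypothesis of Lemma~\ref{lem:balance}.

List $T$ in order of removal. Since $\eps_i-\alpha_i$ depends only on earlier coefficients, requiring $x_i+\eps_i$ to be odd assigns a coset of $2\Z$ to $\alpha_i$. The lemma gives such coefficients with $\xi\in K$. In particular $\|\eps\|_\infty\le5/2+R\sqrt\kappa<3$. The other bounds in \eqref{eq:sup} and \eqref{eq:mgf} follow from the definition of $K$.
\end{proof}

\section{The hierarchy of blocks}\label{sec:levels}

A sublattice $\Lambda'\subseteq\Lambda$ is \emph{primitive} if it is the intersection of $\Lambda$ with a subspace. The quotient $\Lambda/\Lambda'$ is then the projection of $\Lambda$ orthogonally to $\Lambda'$, and its determinant is $\det\Lambda/\det\Lambda'$. The zero lattice has determinant $1$. We use the following fact, proved in Section~\ref{sec:lattice}.

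\begin{thm}\label{thm:cover}
Let $\Lambda\subset\R^n$ be a lattice, not necessarily of full rank, all of whose quotients have determinant at most $1$. Then every point of its span is within $\ell_\infty$ distance $O(\sqrt{\log n})$ of $\Lambda$.
\end{thm}

Fix a block system and a set $C\subseteq[n]$. For a rational subspace $V\subseteq\R^C$ consisting of balanced vectors, define
$$\val_C(V)=\log\det(V\cap\Z^C)+|C|-\dim V,\qquad\psi(C)=\min_V\val_C(V).$$
Refining the blocks cannot decrease $\psi(C)$. Suppose there are $M$ blocks, each containing at most $b$ elements of $C$. Take $V$ to consist of all balanced vectors. Since $\det(V\cap\Z^C)=\det(V^\perp\cap\Z^C)$, Hadamard's inequality gives
\begin{equation}\label{eq:psi}
\psi(C)\le M(1+\tfrac12\log b).
\end{equation}
Say that $C$ \emph{represents} $i\notin C$ if $\psi(C\cup\{i\})<\psi(C)+1/2$.

\begin{lem}\label{lem:core}
There is a subspace $W\subseteq\R^C$ of balanced vectors, each within $\ell_\infty$ distance $O(\sqrt L)$ of $W\cap\Z^C$, with the following property. If $C$ represents $i$, then there is $q_i\in\Z^C$, within Euclidean distance $2$ of $W$, such that $e_i-q_i$ is balanced.
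\end{lem}

\begin{proof}
Call $V$ \emph{good} if $\val_C(V)\le\psi(C)+1/2$, and let $W$ be the sum of all good subspaces. The logarithm of the lattice determinant is submodular. So for good $V$ and any rational $V'\subseteq W$,
$$\val_C(V'+V)\le\val_C(V')+\val_C(V)-\val_C(V'\cap V)\le\val_C(V')+\tfrac12.$$
If $V'$ has codimension $d$ in $W$, adding at most $d$ good subspaces takes $V'$ to $W$. The corresponding quotient of $W\cap\Z^C$ thus has determinant at most $e^{3d/2}$. After scaling by $e^{-3/2}$, Theorem~\ref{thm:cover} gives the covering property.

Suppose $C$ represents $i$. Let $V$ attain $\psi(C\cup\{i\})$, and put $V_0=V\cap\R^C$. If $V=V_0$, its value would be at least $\psi(C)+1$. So the integer points of $V$ are generated by those of $V_0$ and one further vector $v$, with $v_i\ne0$. If $h$ is the distance from $v$ to $V_0$, then
$$\val_C(V_0)+\log h=\psi(C\cup\{i\})<\psi(C)+\tfrac12.$$
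Since $h\ge|v_i|\ge1$, the space $V_0$ is good. Also $h<e^{1/2}<2$, so $v=\pm(e_i-q_i)$ for some $q_i\in\Z^C$. This $q_i$ is within distance $h$ of $V_0\subseteq W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:levels}]
Write $P$ as a union of independent random sets $P_1,\dots,P_J$ of a common density $p_0\ge n^{-3\delta}/J$. Start with $S_1=[n]$, all other $S_\tau$ and all cores empty, and one block per order at each level. As long as one of the following rules applies at some level $\tau\le J$, apply it, breaking ties deterministically.
\begin{enumerate}[label=(\alph*)]
\item If a block has more than $\ell$ elements of $S_\tau$, cut it so as to divide them as evenly as possible.
\item Do the same if it has more than $b$ elements of $C_\tau$.
\item If an element of $S_{\tau+6}$ is not alone in its block, isolate it with at most two cuts.
\item If $C_\tau$ does not represent some $i\in S_\tau\setminus S_{\tau+1}$, add $i$ to $S_{\tau+1}$. If $i\in P_\tau$, add it to $C_\tau$ as well.
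\end{enumerate}
The process only adds elements and cuts, so it stops. At that point (i) holds.

Apply Lemma~\ref{lem:core} at level $\tau$. Let $Q$ have columns $q_i$, and let $U_\tau$ be $Q$ followed by the orthogonal projection onto $W^\perp$. This gives (ii). For integral $z$, choose $y\in W\cap\Z^{C_\tau}$ within $\ell_\infty$ distance $O(\sqrt L)$ of $(Q-U_\tau)z\in W$. Then $g=Qz-y$ satisfies (iii).

It remains to bound the final sizes. In one order and at one level, any two cuts made by (a) are separated by at least $\ell/2$ elements of $S_\tau$, and each such cut is that far from the ends. The same holds for (b), with $b/2$ elements of $C_\tau$. So level $\tau$ has at most
$$k\big(1+2|S_\tau|/\ell+2|C_\tau|/b+2|S_{\tau+6}|\big)$$
blocks. Each addition to the core raises $\psi$ by at least $1/2$, so $|C_\tau|\le2\psi(C_\tau)$. Since $(2k/b)(1+\frac12\log b)\le1/4$, inequality \eqref{eq:psi} yields
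$$|C_\tau|=O(k\log k)\big(1+|S_\tau|/\ell+|S_{\tau+6}|\big).$$

Membership of $i$ in $P_\tau$ is examined only when $i$ enters $S_{\tau+1}$. The answers at level $\tau$ thus form an initial segment of a sequence of independent trials. By the Chernoff bound, the first $m$ trials have fewer than $p_0m/2-2L$ successes with probability at most $n^{-2}$. A union bound over $m\le n$ and $\tau\le J$ shows that, with probability $1-o(1)$,
$$|S_{\tau+1}|\le\frac{2|C_\tau|+4L}{p_0}\le n^{4\delta}\big(1+|S_\tau|/\ell+|S_{\tau+6}|\big)\qquad\text{for all }\tau\le J.$$
Put $N_\tau=n^{1-\delta(\tau-1)}$ and $a=\max_\tau|S_\tau|/N_\tau\ge1$. Since $N_{\tau+1}\ge n^{5\delta}$ for $\tau\le J$, the last display gives $|S_{\tau+1}|/N_{\tau+1}\le3an^{-\delta}<a$. The maximum is therefore attained at $\tau=1$. Hence $a=1$ and $|S_{J+1}|\le n^{5\delta}\le\ell$.
\end{proof}

\section{From odd integers to signs}\label{sec:absorb}

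We show that every subset of a sparse random set can be imitated, in all $k$ orders at once, by a subset of a denser random set.

\begin{lem}\label{lem:twin}
Place each vertex independently in $X$ with probability $p$, in $Q$ with probability $q\ge n^\delta p$, and otherwise in neither. With probability at least $1-n^{-\delta/6}$, every $K\subseteq X$ has a \emph{twin} $K^*\subseteq Q$ satisfying $\|\one_K-\one_{K^*}\|=O(k^{12})$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Label the vertices outside $P$ independently so as to obtain disjoint random sets $Q_a^\pm$ of density $n^{-2\delta}$, for integers $1\le a\le L$, and $R^\pm$ of density $1/4$. Let $Q^\pm=\bigcup_aQ_a^\pm$. With probability $1-o(1)$, Lemma~\ref{lem:twin} holds for all the pairs $(P,Q_a^\pm)$ and $(Q^\pm,R^\pm)$.

Let $A$ consist of $Q^+$, $Q^-$ and their twins in $R^+$, $R^-$. Color $Q^\pm$ by $\mp1$ and its twin by $\pm1$. This coloring of $A$ has norm $O(k^{12})$. Given $g$, for each $a\le\|g\|_\infty$ and each sign, reverse the colors on a twin in $Q_a^\pm$ of the set $\{i:\pm g_i\ge a\}$. This adds $2g$, up to an error of norm $O(k^{12}\|g\|_\infty)$.
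\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twin}]
Put $h=16k/\delta=16k^4$. For each order, fix a tree of nested intervals of depth $h$, with root $[n]$, singleton leaves, and at most $\lceil n^{1/h}\rceil$ children per node. A node is \emph{heavy} for $K$ if it contains more than $h^2$ elements of $K$. The maximal nodes that are not heavy are the \emph{cells} of $K$, and they partition $[n]$. The \emph{type} of $K$ records, for each order, the cells and the number of elements of $K$ in each cell.

Let $|K|=f\ge1$. One tree has at most $f/h$ heavy nodes, and there are at most $n^{2f/h}$ ways to choose them. They determine at most $n^{1/h}f$ cells, for which there are at most $(2en^{1/h})^f\le n^{2f/h}$ lists of counts. Sets of size $f$ therefore have at most $n^{4kf/h}=n^{\delta f/4}$ types.

Split $Q$ randomly into $\lfloor\log_2n\rfloor+1$ classes of density $q'\ge q/2L$, and fix one class $Q'$. We claim that, with probability $1-O(n^{-\delta/5})$, every nonempty $K\subseteq X$ has the same type as some $K'\subseteq K\cup Q'$ with $|K'\cap K|\le|K|/2$.

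The proof of the claim follows \cite{PP24}. For a type $\vartheta$ and a set $T$, let $\mathcal E(\vartheta,T)$ be the event that $Q'\cup T$ contains a set of type $\vartheta$ and that every such set contains $T$. This event depends only on the labels outside $T$. Given $K$ of type $\vartheta$, choose $K'\subseteq K\cup Q'$ of that type with $T=K'\cap K$ as small as possible. Then $\mathcal E(\vartheta,T)$ holds and $T\subseteq X$. For a type of size $f$,
$$\sum_{|T|>f/2}\Pr[T\subseteq X,\ \mathcal E(\vartheta,T)]=\sum_{|T|>f/2}\Big(\frac p{q'}\Big)^{|T|}\Pr[T\subseteq Q',\ \mathcal E(\vartheta,T)]\le\Big(\frac p{q'}\Big)^{f/2}2^f.$$
The inequality holds because, for given $Q'$, all the sets $T$ being counted lie inside one set of type $\vartheta$. Summing over types bounds the failure probability by $\sum_{f\ge1}(2\sqrt{2L}\,n^{-\delta/4})^f=O(n^{-\delta/5})$. This proves the claim.

With probability at least $1-n^{-\delta/6}$, the claim holds for all the classes $Q_0,Q_1,\dots$. Starting from $K_0=K$, choose $K_j'\subseteq K_j\cup Q_j$ as in the claim and put $K_{j+1}=K_j'\cap K_j$. We reach the empty set before the classes run out. Let $K^*=\bigcup_j(K_j'\cap Q_j)$, so that
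$$\one_K-\one_{K^*}=\sum_j(\one_{K_j}-\one_{K_j'}).$$

Fix $(\sigma,i)$, and let $I_j$ be the cell of $K_j$ in the order $\sigma$ that contains $i$. The $j$th summand has sum zero on every cell of $K_j$. It therefore contributes at most $|(K_j\setminus K_{j+1})\cap I_j|$ in absolute value to the initial segment ending at $i$. The cell $I_j$ takes at most $h+1$ values. If it first equals $I$ at step $j_0$, the steps with $I_j=I$ contribute at most $|K_{j_0}\cap I|\le h^2$ in total. The whole sum is thus at most $(h+1)h^2=O(k^{12})$.
\end{proof}

\section{A covering inequality for lattices}\label{sec:lattice}

A lattice is \emph{stable} if it has determinant $1$ and no sublattice has smaller determinant. Letwin, Reis and Rothvoss \cite{LRR26} recently obtained covering theorems for such lattices using strongly log--concave measures, and we claim no novelty for the statement of Theorem~\ref{thm:cover}. For completeness, we derive it from three earlier results.

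Call a random vector $X$ \emph{$s$--subgaussian} if $\E e^{\langle u,X\rangle}\le e^{s^2\|u\|_2^2/2}$ for all $u$. By H\"older's inequality, these parameters add under sums, even without independence.

\begin{thm}[{\cite[Corollary 1.2]{HST26}}]\label{thm:hst}
There is an absolute constant $q$ such that every $1$--subgaussian vector has the law of a sum of $q$ standard Gaussian vectors, not necessarily independent.
\end{thm}

\begin{thm}[\cite{RS17}]\label{thm:rs}
For any lattice $\Lambda$, the function $\rho(x)=\sum_{z\in\Lambda}e^{-\|x-z\|_2^2/2}$ satisfies $\rho(x)^2\rho(y)^2\le\rho(0)^2\rho(x+y)\rho(x-y)$.
\end{thm}

\begin{thm}[{\cite[Theorem 6.7]{RS24}, with the slicing theorem \cite{KlL25}}]\label{thm:stable}
A stable lattice of rank $d$ has Euclidean covering radius $O(\sqrt d)$.
\end{thm}

Write $\Theta(\Lambda)=\rho(0)$. Poisson summation gives $\Theta(\Lambda)\ge1/\det\Lambda$, and $\Theta(\Lambda)\le\Theta(\Lambda')\Theta(\Lambda/\Lambda')$ for primitive $\Lambda'$. Also $\rho(x)\ge e^{-\|x\|_2^2/2}\rho(0)$, by pairing $z$ with $-z$. Integrating this over the Voronoi cell and using Theorem~\ref{thm:stable}, we find an absolute constant $c_1>0$ such that $\Theta(\Lambda)<e^{c_1\rank\Lambda}$ for all nonzero stable $\Lambda$. Put $T=(2q+1)^2$ and $\eta=T^{-2}$.

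\begin{lem}\label{lem:flow}
Let $\Lambda\subset\R^d$ have full rank. Suppose the distribution on $\Lambda$ proportional to $e^{-\|z\|_2^2/2}$ has covariance at least $(1-\eta)I$. Then some $2q$--subgaussian vector is uniform modulo $\Lambda$.
\end{lem}

\begin{proof}
Let $\rho_t$ be the density of $N(0,tI)$ modulo $\Lambda$, and put $F_t=\log\rho_t$. The hypothesis says that $\nabla^2F_1(0)\succeq-\eta I$. Letting $y\to0$ in Theorem~\ref{thm:rs} gives $\nabla^2F_1(x)\succeq\nabla^2F_1(0)$ for all $x$. So $\rho_1(x)e^{\eta\|x\|_2^2/2}$ is log--convex. The same holds for $\rho_t$ with $t\ge1$, since $\rho_t$ is a mixture of translates of $\rho_1$. Thus
$$F_t(x+u)\ge F_t(x)+\langle u,\nabla F_t(x)\rangle-\eta\|u\|_2^2/2.$$
Exponentiating and integrating over $\R^d/\Lambda$ shows that $\nabla F_t$ is $\sqrt\eta$--subgaussian under $\rho_t$.

Let $X_1$ be standard Gaussian, and solve $\dot X_t=-\frac12\nabla F_t(X_t)$. The vector field is smooth and periodic, and $\rho_t$ solves its continuity equation. Hence $X_t$ has density $\rho_t$ modulo $\Lambda$. By Jensen's inequality, $X_T-X_1$ is $(T\sqrt\eta/2)$--subgaussian. So $X_T$ is $2$--subgaussian and has the same law modulo $\Lambda$ as $N(0,TI)$.

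Now let $Y$ be $2q$--subgaussian, and let $G$ be an independent standard Gaussian. By Theorem~\ref{thm:hst}, $Y+G$ is a sum of $q$ vectors with law $N(0,TI)$. Couple each of them with a copy of $X_T$ that is congruent to it modulo $\Lambda$. The sum of the copies is $2q$--subgaussian and congruent to $Y+G$. Starting from $Y=0$ and iterating, we obtain for every positive integer $t$ a $2q$--subgaussian vector with density $\rho_t$ modulo $\Lambda$. These laws are tight, and any weak limit as $t\to\infty$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Scale $\Lambda$ by $e^{-2c_1/\eta}$. We show by induction on the rank $d$ that some $2q$--subgaussian vector $X$ in its span is uniform modulo $\Lambda$. This suffices, because then $\|X\|_\infty=O(\sqrt{\log n})$ with probability greater than $1/2$, and every point of a torus is a sum of two points from any subset of measure greater than $1/2$.

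Let $d\ge1$. We use an extremal argument modeled on the splitting of stable lattices in \cite{RS24}. Consider pairs $(\Gamma,Q)$, where $\Gamma\subseteq\Lambda$ is primitive and $Q\ge\|\cdot\|_2^2$ is a quadratic form on its span. A subscript $Q$ means that $Q$ is used as the squared norm. Call the pair \emph{admissible} if $\det_Q\Gamma'\ge\det_Q\Gamma$ for all primitive $\Gamma'\subseteq\Gamma$, including $\Gamma'=0$. Among admissible pairs, maximize
$$H(\Gamma,Q)=\log\Theta_Q(\Gamma)+(1-\eta)\log{\det}_Q\Gamma-c_1\rank\Gamma.$$
The maximum exists. Indeed $\det\Gamma\le\det_Q\Gamma\le1$, which leaves finitely many $\Gamma$, each with a compact set of admissible forms.

A sublattice $\Gamma_0$ of least Euclidean determinant is admissible with the Euclidean form. For this pair, $H\ge-\eta\log\det\Gamma_0-c_1d\ge c_1d>0$. The maximizer $(\Gamma,Q)$ therefore has $\Gamma\ne0$.

If $\det_Q\Gamma'=\det_Q\Gamma$ for a proper primitive $\Gamma'$, then $\Gamma/\Gamma'$ is stable for $Q$. Passing to $\Gamma'$ would then preserve admissibility and increase $H$. So all these inequalities are strict. Only finitely many sublattices have determinant below a given bound, so $(\Gamma,Q+s\varphi^2)$ is admissible for every linear functional $\varphi$ and all small $s>0$. The derivative of $H$ at $s=0$ cannot be positive, which says that
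$$\E\,\varphi(z)^2\ge(1-\eta)\max_{Q(x)\le1}\varphi(x)^2,$$
where $z\in\Gamma$ has probability proportional to $e^{-Q(z)/2}$.

Lemma~\ref{lem:flow} now gives a vector $X'$ that is uniform modulo $\Gamma$ and $2q$--subgaussian with respect to $Q$. Since $Q\ge\|\cdot\|_2^2$, it is also $2q$--subgaussian in the Euclidean sense. By induction there is an independent $2q$--subgaussian vector $X''$, orthogonal to $\Gamma$, that is uniform modulo $\Lambda/\Gamma$. The sum $X'+X''$ is uniform modulo $\Lambda$. By independence and orthogonality, it is $2q$--subgaussian.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIK11} B. Applebaum, Y. Ishai and E. Kushilevitz. How to garble arithmetic circuits. FOCS, 2011.
\bibitem{BDGL18} N. Bansal, D. Dadush, S. Garg and S. Lovett. The Gram--Schmidt walk: a cure for the Banaszczyk blues. STOC, 2018.
\bibitem{BN26} N. Bansal and A. Nikolov. Discrepancy theory: an algorithmic and geometric perspective. arXiv:2608.00140, 2026.
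\bibitem{Bo90} G. Bohus. On the discrepancy of 3 permutations. \emph{Random Structures Algorithms} 1, 1990.
\bibitem{Fr18} C. Franks. A simplified disproof of Beck's three permutations conjecture and an application to root--mean--squared discrepancy. arXiv:1811.01102, 2018.
\bibitem{GFL26} Guo, Fang and Lu. Preprint proving the Koml\'os conjecture, September 2026. See \cite{KL26} for an account.
\bibitem{HST26} D. M. Hua, A. Song and S. Tudose. On Talagrand's convexity conjecture. arXiv:2605.10908, 2026.
\bibitem{IK00} Y. Ishai and E. Kushilevitz. Randomizing polynomials: a new representation with applications to round--efficient secure computation. FOCS, 2000.
\bibitem{KL26} S. R. Karingula and S. Lovett. An elementary proof of the Koml\'os conjecture. arXiv:2609.20979, 2026.
\bibitem{KlL25} B. Klartag and J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.} 35, 2025.
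\bibitem{LRR26} B. Letwin, V. Reis and T. Rothvoss. Strongly log--concave measures and lattices. arXiv:2610.29238, 2026.
\bibitem{LN24} L. Li and A. Nikolov. On the gap between hereditary discrepancy and the determinant lower bound. \emph{SIAM J. Discrete Math.} 38, 2024.
\bibitem{LSV86} L. Lov\'asz, J. Spencer and K. Vesztergombi. Discrepancy of set--systems and matrices. \emph{European J. Combin.} 7, 1986.
\bibitem{NNN12} A. Newman, O. Neiman and A. Nikolov. Beck's three permutations conjecture: a counterexample and some consequences. FOCS, 2012.
\bibitem{NN11} A. Newman and A. Nikolov. A counterexample to Beck's conjecture on the discrepancy of three permutations. arXiv:1104.2922, 2011.
\bibitem{Ni93} N. Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H os is Eighty}, Vol. 1, 1993.
\bibitem{PP24} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.} 37, 2024.
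\bibitem{RS17} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31, 2017.
\bibitem{RS24} O. Regev and N. Stephens-Davidowitz. A reverse Minkowski theorem. \emph{Ann. of Math.} 199, 2024. arXiv:1611.05979.
\bibitem{Sp87} J. Spencer. \emph{Ten Lectures on the Probabilistic Method}. SIAM, 1987.
\bibitem{SST01} J. Spencer, A. Srinivasan and P. Tetali. The discrepancy of permutation families. Manuscript, 2001.
\end{thebibliography}

\end{document}
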